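\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\N{{\mathbb N}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\A{{\mathbb A}}
\def\e{\varepsilon}
\def\col{{\mathcal O}_{\lambda}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title{The Gromov width and ball packings of coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\col$ be a coadjoint orbit of a compact connected Lie group, other than a projective space, a quadric or $\P^1\times\P^{n-1}$. We prove that finitely many closed balls embed symplectically and disjointly into $\col$ if and only if their total volume is less than that of $\col$ and each capacity is less than
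$$\min\{\,|\langle\alpha^\vee,\lambda\rangle| : \alpha^\vee\textrm{ a coroot},\ \langle\alpha^\vee,\lambda\rangle\neq0\}.$$
The point $\lambda$ need not be regular or rational. The case of one ball gives the conjectured formula for the Gromov width of every coadjoint orbit. The proof degenerates the orbit to a bundle of toric domains over a curve of positive genus, governed by a Newton-Okounkov body at a very general point, and packs this bundle by the method recently used to solve the Siegel-Yao conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Since Gromov's work \cite{G} it has been known that volume alone does not decide which balls fit into a symplectic manifold. Consider the closed ellipsoids
$$E(a_1,\ldots,a_n)=\Big\{z\in\C^n\ \Big|\ \sum_{j=1}^n \pi|z_j|^2/a_j\leq1\Big\}$$
with the standard form $\omega_0$. Such an ellipsoid has volume $a_1\cdots a_n/n!$, and $B(a)=E(a,\ldots,a)$ is the ball of {\bf capacity} $a$. Embeddings of compact sets are understood to be defined on a neighborhood. The {\bf Gromov width} of a symplectic $2n$-manifold is the supremum of the capacities of balls that embed into it symplectically. The {\bf ball packing problem} asks, more generally, which unions $B(a_1)\sqcup\ldots\sqcup B(a_N)$ embed.

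Let $K$ be a compact connected Lie group and let $\col\subset\mathfrak k^*$ be the coadjoint orbit through a point $\lambda$ of the positive Weyl chamber. It carries the {\bf Kostant-Kirillov-Souriau form} $\omega_\lambda$, which we normalize so that the torus invariant sphere through $\lambda$ attached to a root $\alpha$ has area $|\langle\alpha^\vee,\lambda\rangle|$. The orbit is a complex flag variety, of complex dimension $n$, say; we assume $n>0$. With $\alpha$ running over the positive roots for which $\langle\alpha^\vee,\lambda\rangle\neq0$, and $\rho$ the half sum of all positive roots, put
$$w(\lambda)=\min_\alpha\,\langle\alpha^\vee,\lambda\rangle,\qquad\textrm{and recall that}\qquad \vol\col=\prod_\alpha\frac{\langle\alpha^\vee,\lambda\rangle}{\langle\alpha^\vee,\rho\rangle}.$$
We call $\col$ {\bf exceptional} if it is biholomorphic to $\P^n$, to the smooth quadric $Q^n\subset\P^{n+1}$, or to $\P^1\times\P^{n-1}$. Only the first two types occur when $K$ is simple. Our main result is the following.

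\begin{theorem}\label{main}
Let $\col$ be any non-exceptional coadjoint orbit of a compact connected Lie group. Let $E_i=E(a_{i1},\ldots,a_{in})$, $1\leq i\leq N$, be ellipsoids with $a_{ij}<w(\lambda)$ for all $i$ and all $j\leq n-1$. Then $E_1\sqcup\ldots\sqcup E_N$ embeds symplectically into $\col$ if and only if
$$\vol E_1+\ldots+\vol E_N<\vol\col.$$
\end{theorem}

For balls the size restriction is necessary, by a theorem of Caviedes Castro.

\begin{theorem}[\cite{C}]\label{upper}
The Gromov width of $\col$ is at most $w(\lambda)$.
\end{theorem}

This is stated in \cite{C} for simple groups. In Section \ref{flags} we recall the argument in a form that covers all compact groups. The two theorems together solve the packing problem.

\begin{corollary}\label{balls}
If $\col$ is not exceptional, then $B(a_1)\sqcup\ldots\sqcup B(a_N)$ embeds symplectically into $\col$ if and only if
$$\max_i a_i<w(\lambda)\qquad\textrm{and}\qquad a_1^n+\ldots+a_N^n<n!\,\vol\col.$$
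\end{corollary}

\begin{corollary}\label{width}
Every coadjoint orbit $\col$ of a compact connected Lie group has Gromov width $w(\lambda)$.
\end{corollary}

For simple groups, Corollary \ref{width} is known as the Karshon-Tolman conjecture. It was proved for Grassmannians in \cite{KT,Lu}, and for unitary and (most) orthogonal orbits in \cite{P}. Halacheva and Pabiniak \cite{HP} proved it for regular orbits of the symplectic group with $\lambda$ on a rational line. Fang, Littelmann and Pabiniak \cite{FLP} then treated all $\lambda$ on rational lines, and Alekseev, Hoffman, Lane and Li \cite{AHLL} all regular $\lambda$, in every type. Hoffman and Lane \cite{HL} reduced the remaining cases to an algebraic conjecture. The statement about one ball is the easy part of our result: it can also be deduced from the relation between Seshadri constants and embeddings of balls \cite{MP}, applied to real K\"ahler classes.

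Less was known about several balls. Kaveh \cite{Ka} showed that a smooth projective variety of degree $d$ is fully packed by $d$ equal balls, and Buse and Hind \cite{BH} showed that a closed rational symplectic manifold is fully packed by any sufficiently large number of equal balls. Both results apply to rational orbits. For arbitrary capacities, a recent preprint of OpenAI \cite{O} proves the conjecture of Siegel and Yao \cite{SY}: when $n\geq3$, balls embed into the interior of $B(w)$ exactly when the volume inequality holds and $a_i+a_j<w$ for $i\neq j$. This also settles $\P^n$ for $n\geq 3$. We are not aware of an earlier solution of the packing problem for any other coadjoint orbit with $n\geq3$.

The next theorem concerns the exceptional orbits. Its first part is classical, and shows that for simple groups and $n\geq2$ the hypothesis of Corollary \ref{balls} cannot be weakened.

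\begin{theorem}\label{exceptional}
Write $w=w(\lambda)$, order the capacities as $a_1\geq a_2\geq\ldots\geq a_N$, and put $a_i=0$ for $i>N$.
\begin{enumerate}
\item Every ball packing of $\P^n$ satisfies $a_1+a_2<w$, and every ball packing of $Q^n$, $n\geq3$, satisfies $a_1+a_2+a_3<2w$. The criterion of Corollary \ref{balls} fails for these orbits when $n\geq2$.
\item If $n\geq3$, Theorem \ref{main} holds for exceptional orbits with $w/2$ in place of $w$.
\item Suppose that $n\geq4$ and $a_3<w/2$, or that $n=3$ and $a_2<w/2$. Then the balls embed into $Q^n$ if and only if
$$a_1<w,\qquad a_1+a_2+a_3<2w,\qquad a_1^n+\ldots+a_N^n<2w^n.$$
\end{enumerate}
\end{theorem}

We do not settle the remaining packings of quadrics; see Section \ref{comments}.

The proof has two halves. The first is a way of packing a bundle of toric domains over a surface with a handle, which requires only a volume inequality. This method is due to \cite[Sections 2 and 3]{O}. We give a full proof of the variant we need, for fibers with smooth boundary and for ellipsoids. The second half, which is the new part, produces such a bundle with almost all the volume and with the largest possible fiber. In \cite{O} the bundles are written down explicitly for $\P^n$ and its blow-up. For a general $\lambda$ the symplectic class is not proportional to the class of the divisors that cut out the base curve, and we read the bundle off a Newton-Okounkov body instead. We adapt the degenerations of Kaveh \cite{Ka} and Witt Nystr\"om \cite{WN}, keeping the last curve of the flag intact. The result, Theorem \ref{general}, applies to all smooth projective varieties.

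{\bf Organization.} Section \ref{tools} collects the symplectic and algebraic tools. Section \ref{proof} contains the degeneration and the proofs of the statements above.

\section{Tools}\label{tools}

Throughout, $m=n-1$. On $\C^m$ we use $p_j=\pi|z_j|^2$ and $\theta_j=\arg z_j/2\pi$, so that $\omega_0=\sum dp_j\wedge d\theta_j$. Functions of $p$ are also regarded as functions of $z$. We normalize $d^c$ by $d^c\log|z_j|^2=d\theta_j$.

\subsection{Rearranging convex functions by Hamiltonian maps}

Call a set $Y=\{p\in\R^m_{\geq0}\mid g(p)\leq0\}$ {\bf admissible} if $g$ is a smooth convex function on $\R^m$ with $g(0)<0$ and with positive partial derivatives. Then $Y$ is compact and convex, and decreasing a coordinate does not lead out of it. Its {\bf outer boundary} is $\partial^+Y=Y\cap\{g=0\}$. The set $W_Y=\{z\in\C^m\mid p(z)\in Y\}$ is a compact domain with smooth boundary, lying over $\partial^+Y$. Let $\Ham(Y)$ be the group of time-one maps of Hamiltonians with compact support in the interior of $W_Y$.

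Fix $j$ and write $p=(q,y)$ with $y=p_j$. Then $Y=\{q\in Y',\ 0\leq y\leq\ell(q)\}$, where $Y'\ni0$ is compact and convex and $\ell$ is smooth. For a continuous convex function $f$ on $Y$ put
$$S_jf(q,y)=\min_{0\leq u\leq\ell(q)-y}\max\{f(q,u),f(q,u+y)\}.$$
This is the increasing rearrangement of $f(q,\cdot)$. It is continuous, and it is convex because it is obtained from a jointly convex function by minimizing over $u$. The operator $S_j$ preserves integrals, minima, maxima and order, and commutes with adding constants. In particular it is $1$-Lipschitz in the uniform norm. The same holds for $S=S_m\circ\cdots\circ S_1$. Since $S_jf(q,0)$ is the minimum of $f(q,\cdot)$, we also have $Sf(0)=\min f=\min Sf$.

\begin{lemma}[cf.\ \cite{O}]\label{rearrange}
For every continuous convex $f$ on $Y$ and every $\e>0$ there is $\phi\in\Ham(Y)$ with $f\circ\phi\leq Sf+\e$.
\end{lemma}

\begin{proof}
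By composing maps it suffices to treat one operator $S_j$. By uniform approximation we may assume that $f$ is smooth and convex on $\R^m$. For $v\in[0,1]$ put $f_q(v)=f(q,v\ell(q))$ and $f_q^*(v)=S_jf(q,v\ell(q))$. Let $D$ be the open disc of area one. We first construct Hamiltonian isotopies $\psi^q_t$ of $D$, smooth in $q\in Y'$ and supported in a fixed compact set, such that
\begin{equation}\label{planar}
f_q(\pi|\psi_1^q(\zeta)|^2)\leq f_q^*(\pi|\zeta|^2)+\e .
\end{equation}

Choose $0<\varrho<1/3$ with $f_q^*(\min\{v+2\varrho,1\})\leq f_q^*(v)+\e/2$ for all $q,v$. Put $\kappa(x)=1/(x(1-x))$ and choose $\delta>0$ with $2\delta\kappa(\varrho/4)\leq\e/2$. Polar coordinates $(v,\theta)$ identify the open unit square with a slit copy of $D$, preserving area. On the square, the function
$$\tilde f_q(v,\theta)=f_q(v)+\delta\kappa(v)+\delta\kappa(\theta)$$
is proper and has positive definite Hessian. Let $U_q(v)$ be its sublevel set of area $v$. Action-angle coordinates, with the angle measured from the horizontal ray through the minimum, give area preserving embeddings $e_q$ of the annulus $\{\varrho/2\leq\pi|\zeta|^2\leq1-\varrho/2\}$ into $D$. They are smooth in $q$ and send the circle enclosing area $v$ to $\partial U_q(v)$.

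The areas of the complementary regions match, so $e_0$ extends to a compactly supported area preserving diffeomorphism of $D$ by Moser's argument. Every such diffeomorphism is Hamiltonian. The isotopy $t\mapsto e_{tq}$ preserves enclosed areas, so it has zero flux and is generated by Hamiltonians on the image annuli. Cut these off near the edges and concatenate the two isotopies. We obtain $\psi_t^q$ such that $\psi_1^q$ maps the centered disc of area $v$ onto $U_q(v)$ whenever $\varrho\leq v\leq1-\varrho$.

Let $v=\pi|\zeta|^2\leq1-2\varrho$ and $v'=\max\{v,\varrho\}$. The part of the square where $f_q\leq f_q^*(v'+\varrho)$ has area at least $v'+\varrho$. Removing the points within $\varrho/4$ of the boundary leaves area at least $v'$, and on what is left $\tilde f_q\leq f_q^*(v'+\varrho)+\e/2$. The same bound therefore holds on $U_q(v')$, which contains $\psi_1^q(\zeta)$. Since $f_q\leq\tilde f_q$, this gives \eqref{planar}. For $v>1-2\varrho$, \eqref{planar} follows from $\max f_q=f_q^*(1)$.

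Let $H_t^q$ generate $\psi_t^q$. Choose a smooth $\chi\colon Y'\to[0,1]$ that vanishes near $\{\ell=0\}$ and equals $1$ wherever the oscillation of $f_q$ exceeds $\e$. The Hamiltonian
$$\ell(q)\chi(q)\,H^q_{\chi(q)t}\big(z_j/\sqrt{\ell(q)}\big)$$
has compact support in the interior of $W_Y$. Its flow preserves $q$ and moves $z_j$ by the rescaled map $\psi^q_{\chi(q)t}$. Its time-one map satisfies $f\circ\phi\leq S_jf+\e$, by \eqref{planar} where $\chi=1$ and by the oscillation bound elsewhere.
\end{proof}

\begin{lemma}[cf.\ \cite{O}]\label{compare}
Let $h$ be a continuous concave function on $Y$ which is positive on $\partial^+Y$ and has positive mean $\bar h$. Then there are a continuous function $F$ on $Y$ and $\phi\in\Ham(Y)$ with $(F-h)\circ\phi<F$ on $W_Y$.
\end{lemma}

\begin{proof}
Choose $0<\delta<1$ with $(1-\delta)\bar h+\delta h(0)>0$. The map $F\mapsto S((1-\delta)F-h)$ is a contraction of the complete metric space of continuous convex functions on $Y$. Let $F$ be its fixed point and $f=(1-\delta)F-h$, so that $Sf=F$. Taking means gives $\bar F=-\bar h/\delta$.

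We claim that $c=\max F=\max f$ is negative. Every point of $Y$ lies on a segment from $0$ to $\partial^+Y$, so the convex function $f$ attains its maximum at $0$ or at some $p\in\partial^+Y$. In the second case $c\leq(1-\delta)c-h(p)$, whence $c<0$. In the first case $F(0)=\min F\leq\bar F$ gives
$$c=(1-\delta)F(0)-h(0)\leq-(1-\delta)\bar h/\delta-h(0)<0.$$
Now $F-h=f+\delta F\leq f+\delta c$. Apply Lemma \ref{rearrange} to $f$ with $\e<-\delta c$.
\end{proof}

\subsection{Using a handle to construct symplectic embeddings}

Let $\Sigma$ be a compact oriented surface of genus one with one boundary circle. A {\bf toric form} over $Y$ is a smooth family $\eta=(\eta^p)_{p\in Y}$ of one-forms on $\Sigma$, regarded as a one-form on $\Sigma\times W_Y$. It is {\bf positive} if $d_\Sigma\eta^p>0$ for all $p$. Its {\bf area} is the function $\Area_\eta(p)=\int_\Sigma d_\Sigma\eta^p$. Functions of $p$ Poisson commute, so
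\begin{equation}\label{top}
(\omega_0+d\eta)^n=n\,\omega_0^m\wedge d_\Sigma\eta .
\end{equation}
Thus $\omega_0+d\eta$ is symplectic when $\eta$ is positive.

We use the following extension principle. Let $\Pi$ be a compact connected oriented surface, and let $\eta^p$ be given near $\partial\Pi$ with $d\eta^p>0$ and $\int_{\partial\Pi}\eta^p>0$. After shrinking the neighborhood, $\eta$ extends to a positive toric form on $\Pi$. Indeed, extend $d\eta^p$ to area forms of total area $\int_{\partial\Pi}\eta^p$, extend $\eta^p$ arbitrarily, and correct it by a compactly supported primitive of the difference. This primitive can be chosen linearly, hence smoothly in $p$.

\begin{proposition}[cf.\ \cite{O}]\label{handle}
Let $\eta$ be a positive toric form over an admissible set $Y$, and let $A$ be continuous and concave with $0<A<\Area_\eta$ on $Y$. Let $b_1,\ldots,b_N\geq0$ be continuous convex functions on $Y$ that vanish on $\partial^+Y$ and satisfy $\sum\int_Yb_i<\int_YA$. Then there are smooth functions $c_i>b_i$ such that the sets
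$$\{(z,\zeta)\in W_Y\times\C\mid\pi|\zeta|^2\leq c_i(p)\},\qquad1\leq i\leq N,$$
embed symplectically and disjointly into $(\Sigma\times W_Y,\omega_0+d\eta)$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{compare} to $h=A-\sum b_i$, and let $\phi_t$ be a Hamiltonian isotopy, compactly supported in the interior of $W_Y$, with $\phi_1=\phi$. Take smooth approximations $F_0$ of $F-h$, $F_1$ of $F$, and $c_i>b_i$ of $b_i$. For close enough approximations and small $\e>0$,
\begin{equation}\label{room}
F_0<F_1\circ\phi^{-1},\qquad \Area_\eta>F_1-F_0+\e+\sum c_i,\qquad\Area_\eta>\e.
\end{equation}
In the interior of $\Sigma$ choose a non-separating annulus $\A=[0,1]\times\R/\Z$ with oriented coordinates $(s,t)$. Choose also disjoint closed discs $D_1,\ldots,D_N$ away from $\A$, each with a coordinate $\zeta$ identifying it with $\{\pi|\zeta|^2\leq1\}$. By \eqref{room} and the extension principle there are two positive toric forms, both equal to $\eta$ near $\partial\Sigma$:
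\begin{itemize}
\item a form $\eta_0$ on $\Sigma$, equal to $\e s\,dt$ near $\A$;
\item a form $\eta_1$ on $\Sigma\setminus\operatorname{int}\A$, equal to $(\e s+F_0)dt$ near $\{s=0\}$, to $(\e s+F_1)dt$ near $\{s=1\}$, and to $c_i(p)|\zeta|^2\,d\arg\zeta/2$ on $D_i$.
\end{itemize}
Let $\chi\colon[0,1]\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ near $1$. On $\A\times W_Y$ define, for $\sigma,\tau\in[0,1]$,
\begin{gather*}
\Psi_\tau(s,t,z)=(s,t,\phi_{\tau\chi(s)}(z)),\\
R_\sigma=\e s+\sigma\big((1-\chi(s))F_0+\chi(s)\,F_1\circ\phi^{-1}\big),\\
\Omega_{\tau,\sigma}=\Psi_\tau^*\big(\omega_0+d(R_\sigma\,dt)\big).
\end{gather*}
By \eqref{room} we have $\partial_sR_\sigma>0$, so $\Omega_{\tau,\sigma}$ is symplectic. Moreover $\Psi_\tau^*\omega_0=\omega_0+d(H_\tau\,ds)$, where $H_\tau$ vanishes near $\partial(\A\times W_Y)$.

We now deform $\omega_0+d\eta$ in three stages. First move $\eta$ linearly to $\eta_0$. Next use $\Omega_{\tau,0}$, $0\leq\tau\leq1$, over $\A$, and keep $\eta_0$ elsewhere. Finally use $\Omega_{1,\sigma}$, $0\leq\sigma\leq1$, over $\A$, and $(1-\sigma)\eta_0+\sigma\eta_1$ elsewhere. The pieces fit: near $s=0$ and $s=1$ the function $R_\sigma\circ\Psi_1$ equals $\e s+\sigma F_0$ and $\e s+\sigma F_1$, respectively.

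We have obtained a piecewise smooth path of symplectic forms $\Omega=\omega_0+d\alpha$ on $\Sigma\times W_Y$. Each $\alpha$ equals $\eta$ near $\partial\Sigma\times W_Y$ and is toric near $\Sigma\times\partial W_Y$. The Moser field $V$, defined by $\iota_V\Omega=-\dot\alpha$, vanishes near the first part of the boundary. Near the second part $\iota_{\partial/\partial\theta_j}\Omega=-dp_j$, so $dp_j(V)=-\dot\alpha(\partial/\partial\theta_j)=0$. Hence $V$ is tangent to the boundary, its flow exists, and the two ends of the path are symplectomorphic. For the final form, the map $(\zeta,z)\mapsto(z,\sqrt{c_i(p)}\,\zeta)$ identifies $D_i\times W_Y$ symplectically with the $i$-th set in the statement.
\end{proof}

\subsection{Coadjoint orbits as flag varieties}\label{flags}

Let $\alpha_i$ and $\varpi_i$ be the simple roots and fundamental weights. Put $\lambda_i=\langle\alpha_i^\vee,\lambda\rangle$ and $I=\{i\mid\lambda_i>0\}$. Then $\col$ is a flag variety $X=G/P$ of a complex semisimple group, and $\omega_\lambda$ is a K\"ahler form on it. The weights $\varpi_i$, $i\in I$, correspond to globally generated line bundles $\mathcal L_i$. Their Chern classes form a basis of $H^2(X,\Z)$, dual to the classes $\ell_i$ of the Schubert curves, and $[\omega_\lambda]=\sum_{i\in I}\lambda_ic_1(\mathcal L_i)$. The bundle $\mathcal L=\bigotimes_{i\in I}\mathcal L_i$ is very ample. Positive coroots are sums of simple ones, so $w(\lambda)=\min_{i\in I}\lambda_i$. Therefore
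\begin{equation}\label{nef}
[\omega_\lambda]-w(\lambda)\,c_1(\mathcal L)\ \textrm{ is a nonnegative combination of the }c_1(\mathcal L_i).
\end{equation}

\begin{lemma}\label{genus}
If $\col$ is not exceptional, the intersection of $n-1$ general divisors in $|\mathcal L|$ is a curve of positive genus. For $|\mathcal L^2|$ this holds for every orbit with $n\geq3$.
\end{lemma}

\begin{proof}
Write $c_1(X)=\sum k_ic_1(\mathcal L_i)$. By Bertini's theorem the curve cut out by $|\mathcal L^d|$ is smooth and connected. By adjunction it has positive genus if $k_i\leq d(n-1)$ for all $i$. It therefore suffices to show that $k_i\leq n+1$ always, and that $k_i\leq n-1$ if $X$ is not exceptional.

The Kobayashi-Ochiai theorem \cite{KO} says that a Fano $n$-fold has index at most $n+1$, that index $n+1$ occurs only for $\P^n$, and that index $n$ occurs only for $Q^n$. This settles the case $|I|=1$. If $|I|\geq2$, consider the fibration $X\to G/P'$ that forgets the index $i$. Its fiber $X'$ is a flag variety of Picard rank one and index $k_i$. So $k_i\leq\dim X'+1$, which is at most $n-1$ unless $G/P'=\P^1$. In that case $G/P'$ is the flag variety of a factor of $G$ of type $A_1$, and $X=\P^1\times X'$. Then $k_i\leq n$, with equality only if $X'=\P^{n-1}$.
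\end{proof}

The obstructions come from Gromov's argument \cite{G,MP,Lu}, which we use in the following form. Suppose that a genus zero Gromov-Witten invariant in a class $\beta\neq0$, with $r$ point insertions and any further insertions, is nonzero. Then the capacities of any $r$ disjointly embedded closed balls satisfy
\begin{equation}\label{gw}
a_1+\ldots+a_r<\omega(\beta).
\end{equation}
On $G/P$ these invariants count rational curves meeting general cycles \cite{FP}. Choose $i$ with $\lambda_i=w(\lambda)$. In the embedding given by $\mathcal L$, the curves of class $\ell_i$ are straight lines. Those through a fixed point form a nonempty smooth projective variety of the expected dimension $k_i-2$. The number of them that meet $k_i-2$ general linear subspaces of codimension two is the Pl\"ucker degree of this variety, which is positive. So \eqref{gw} gives Theorem \ref{upper} for every compact $K$.

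\subsection{Newton-Okounkov bodies at a very general point}\label{okounkov}

Let $M$ be a very ample line bundle on a smooth projective variety $X$ of dimension $n$. Let $U\subset X$ be a Zariski open set with a trivialization of $M$ and an \'etale map $(z_1,\ldots,z_m,\xi)\colon U\to\C^n$. Sections of $M^r$ are then functions on $U$. Fix $x_0\in U$. For a nonzero section $f$ let $\nu(f)\in\N^n$ be the lexicographically smallest exponent in its Taylor series at $x_0$, and let $\Gamma_r$ be the set of values of $\nu$ on $H^0(X,M^r)\setminus\{0\}$. The space $H^0(X,M^r)$ has a basis on which $\nu$ takes each value in $\Gamma_r$ once. The {\bf Newton-Okounkov body} is the closure of $\bigcup_r\conv(\Gamma_r)/r$, and its volume is $c_1(M)^n/n!$ \cite[Theorem A]{LM}. Since $s\Gamma_r\subset\Gamma_{sr}$, the volumes of the polytopes $\conv(\Gamma_r)/r$ come arbitrarily close to this number.

Call a subset of $\N^n$ or of $\R^n_{\geq0}$ {\bf down-closed} if decreasing a coordinate does not lead out of it. The next lemma is a classical Wronskian argument.

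\begin{lemma}\label{down}
If $x_0$ lies outside a countable union of proper subvarieties, then every $\Gamma_r$ is down-closed.
\end{lemma}

\begin{proof}
Let $V=H^0(X,M^r)$. We have $\gamma\notin\Gamma_r$ exactly when the functional $\partial^\gamma|_{x_0}\in V^*$ lies in the span of the $\partial^{\gamma'}|_{x_0}$ with $\gamma'<\gamma$. Regard the $\partial^\gamma$ as elements of $V^*\otimes\C(X)$. For very general $x_0$, each finite set of them has the same rank at $x_0$ as over $\C(X)$. So $\gamma\notin\Gamma_r$ exactly when there is a relation $\partial^\gamma=\sum_{\gamma'<\gamma}h_{\gamma'}\partial^{\gamma'}$ on $V$ with $h_{\gamma'}\in\C(X)$. Differentiating it in the $j$-th coordinate gives a relation of the same kind for $\gamma+e_j$.
\end{proof}

We also need a standard fact about moment maps. Let $\Gamma\subset\N^d$ be finite and down-closed, and suppose that it contains the unit vectors. For $k>0$, the polytope $\Delta=\conv(\Gamma)/k$ is down-closed. Write $\Delta^\circ=\bigcup_{0<r<1}r\Delta$. Given constants $c_\gamma>0$, put $u=\frac1k\log\sum c_\gamma|z^\gamma|^2$ and let $u_j>0$ be its derivative with respect to $|z_j|^2$. Then $dd^cu$ is K\"ahler on $\C^d$, and
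\begin{equation}\label{moment}
z\longmapsto\big(z_j\sqrt{u_j/\pi}\,\big)_{j=1}^d
\end{equation}
is a diffeomorphism from $\C^d$ onto the set where $p\in\Delta^\circ$. It takes $d^cu$ to $\sum p_jd\theta_j$. Indeed, the last statement is a direct computation and shows that the map is a local diffeomorphism. Bijectivity is the convexity theorem \cite[Section 4.2]{F}, applied to each torus orbit in $\C^d$.

\section{Proof of the main result}\label{proof}

We prove a statement about all projective manifolds. Recall that a real divisor class is {\bf pseudo-effective} if it is a limit of effective classes.

\begin{theorem}\label{general}
Let $X$ be a smooth connected projective variety of dimension $n=m+1\geq2$, with a K\"ahler form $\omega$ whose class is a real combination of divisor classes. Let $z_j=s_j/s_j'$, $1\leq j\leq m$, be ratios of sections of line bundles $L_j$, and let $w>0$. Assume that
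\begin{enumerate}
\item the map $z\colon X\dashrightarrow\C^m$ is dominant, and the components of its general fiber are curves of positive geometric genus;
\item each class $[\omega]-w\,c_1(L_j)$ is pseudo-effective.
\end{enumerate}
Let $E_i=E(a_{i1},\ldots,a_{in})$, $1\leq i\leq N$, satisfy $a_{ij}<w$ for $j\leq m$ and $\sum\vol E_i<\vol X$. Then $E_1\sqcup\ldots\sqcup E_N$ embeds symplectically into $X\setminus Z$, for any closed complex submanifold $Z\neq X$, possibly empty or disconnected.
\end{theorem}

\begin{proof}
{\it Step 1: the polytope.}
Choose a rational number $w'<w$ larger than all $a_{ij}$ with $j\leq m$. Each class $[\omega]-w'c_1(L_j)$ is the sum of an ample and a pseudo-effective class, so it is big. Bigness is an open condition. Hence there is a rational ample class $\alpha$, close to $[\omega]$, such that:
\begin{itemize}
\item $[\omega]-\alpha$ contains a K\"ahler form $\omega'$;
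\item each $\alpha-w'c_1(L_j)$ is big;
\item $\alpha^n/n!>\sum\vol E_i$.
\end{itemize}
For sufficiently divisible $k$ there is a very ample $M$ with $c_1(M)=k\alpha$ such that $kw'\in\N$ and each $M\otimes L_j^{-kw'}$ has a nonzero section $\sigma_j$.

Complete $z$ by a rational function $\xi$ to an \'etale map on a Zariski open set $U$ as in Section \ref{okounkov}. Shrink $U$ so that it misses $Z$ and the zeros of the $s_j'$ and $\sigma_j$. Take $x_0\in U$ very general, and translate the coordinates so that they vanish at $x_0$. The section $(z_js_j')^{kw'}\sigma_j$ of $M$ has value $kw'e_j$ under $\nu$. Replace $M$ by a suitable power and $k$ by the corresponding multiple. By Section \ref{okounkov}, we obtain a down-closed set $\Gamma=\Gamma_1$ such that $\Delta=\conv(\Gamma)/k$ satisfies
$$w'e_1,\ldots,w'e_m\in\Delta,\qquad\vol\Delta>\sum\vol E_i.$$
In particular $\Gamma$ contains all the unit vectors.

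Let $\Delta'$ be the projection of $\Delta$ to the first $m$ coordinates. Fix $r<1$ with $rw'>a_{ij}$ for $j\leq m$ and with $\vol(r\Delta)>\sum\vol E_i$. Let $A(p)=\max\{y\mid(p,y)\in r\Delta\}$. This function is continuous and concave on $r\Delta'$, and positive on $(r\Delta')^\circ$. The convex functions
$$b_i(p)=a_{in}\max\Big\{0,\,1-\sum_{j\leq m}p_j/a_{ij}\Big\}$$
on $\R^m_{\geq0}$ have compact support in $(r\Delta')^\circ$, and $\int b_i=\vol E_i$.

Write $r\Delta'=\{p\geq0\mid\max_\mu\Lambda_\mu(p)\leq1\}$, with linear functions $\Lambda_\mu$ having nonnegative coefficients. For small $\e>0$ the function
$$g=\e\log\sum_\mu e^{\Lambda_\mu/\e}+\e\sum_jp_j+\e-1$$
defines an admissible set $Y\subset(r\Delta')^\circ$. As $\e\to0$, these sets eventually contain any compact subset of $(r\Delta')^\circ$, away from $\partial^+Y$. We fix $Y$ so that the supports of the $b_i$ lie in $Y\setminus\partial^+Y$ and
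\begin{equation}\label{mean}
\sum\int_Yb_i<\int_YA.
\end{equation}

{\it Step 2: the bundle.}
Write the elements of $\Gamma$ as $(\beta,l)\in\N^m\times\N$. Choose a basis $f_{\beta,l}$ of $H^0(X,M)$ with lowest terms $z^\beta\xi^l$. Let $C$ be the component of $U\cap\{z=0\}$ through $x_0$. By (1), it is a compact Riemann surface of positive genus with finitely many points removed. Consider the regular functions $g_{\beta,l}=(\partial_z^\beta f_{\beta,l}/\beta!)|_C$. Near $x_0$ we have $g_{\beta,l}=\xi^l+O(\xi^{l+1})$. For $\beta'<\beta$, the derivative $\partial_z^{\beta'}f_{\beta,l}$ vanishes on $C$ near $x_0$, hence on all of $C$.

Take two simple closed curves in $C$ that cross exactly once, at $x_0$, and avoid the finitely many zeros of the functions $g_{\beta,0}$. A thin neighborhood of their union is a surface $\Sigma$ of genus one with one boundary circle, on which no $g_{\beta,0}$ vanishes. For $\tau>0$ define on $\Sigma\times\C^m$
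$$u=\frac1k\log\sum_{(\beta,l)\in\Gamma}\tau^{-2l}|g_{\beta,l}(x)|^2|z^\beta|^2,\qquad\Omega=dd^cu+\omega'|_\Sigma .$$
The form $dd^cu$ is semipositive, and positive on the fibers, so $\Omega$ is K\"ahler. Write $\omega'|_\Sigma=d\vartheta$. Applying \eqref{moment} in each fiber identifies $\Sigma\times\C^m$ with $\Sigma\times\{p\in(\Delta')^\circ\}$. It takes $\Omega$ to $\omega_0+d\eta$, where $\eta=d_x^cu+\vartheta$ is expressed in the variables $(x,p)$. This form is toric, and it is positive by \eqref{top}.

{\it Step 3: the area.}
We claim that $\Area_\eta>A$ on $Y$ when $\tau$ is small. Consider the potential $u_0=\frac1k\log\sum_\Gamma|z^\beta\xi'^{\,l}|^2$ on $\C^m\times\C$. Treating the $\xi'$-plane as the base, we obtain from it a positive toric form $\eta'$ as in Step 2. Let $A_R(p)$ be the integral of $\eta'$ over the circle $|\xi'|=R$. It is strictly increasing in $R$. It equals the last coordinate of the moment map of $u_0$ at the points where $|\xi'|=R$ and the first $m$ moment coordinates are $p$.

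By \eqref{moment}, the preimage of $r\Delta\subset\Delta^\circ$ under this moment map is compact, so it lies in $\{|\xi'|<R\}$ for some $R$. For $p\in Y$ the point $(p,A(p))$ belongs to $r\Delta$. Hence $A(p)=A_{R'}(p)$ for some $R'<R$, and $A_R>A$ on $Y$.

Now substitute $\xi=\tau\xi'$ near $x_0$. As $\tau\to0$, the functions $\tau^{-l}g_{\beta,l}$ converge to $\xi'^{\,l}$ with all derivatives on $|\xi'|\leq R$. The map \eqref{moment} and its inverse depend smoothly on the coefficients $c_\gamma$. So the integral of $\eta^p$ over the circle $|\xi|=\tau R$ converges to $A_R(p)$, uniformly on $Y$. By positivity and Stokes' theorem, $\Area_\eta(p)$ exceeds this integral. The claim follows, and we fix such a $\tau$.

By \eqref{mean}, Proposition \ref{handle} applies. The ellipsoid $E_i$ lies in the interior of the $i$-th set of that proposition. We thus obtain a symplectic embedding $J$ of a disjoint union of slightly larger ellipsoids $E_i'\supset E_i$ into $(\Sigma\times\C^m,\Omega)$.

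{\it Step 4: returning to $X$.}
The map $(z,\xi)$ is \'etale. So there is a holomorphic embedding $\iota$ of a neighborhood of $\Sigma\times\{0\}\subset C\times\C^m$ into $U$, with $\iota(x,0)=x$ and with coordinates $(z,\xi(x))$ at $\iota(x,z)$. Let $B$ bound the entries of the elements of $\Gamma$, and choose positive integers $d_j$ with $d_j>B\sum_{i>j}d_i$. If $(\beta,l)\in\Gamma$ and $\beta'\in\N^m$ is lexicographically larger than $\beta$, then $d\cdot\beta'>d\cdot\beta$. For $t>0$ put $\iota_t(x,z)=\iota(x,t^{d_1}z_1,\ldots,t^{d_m}z_m)$. As $t\to0$,
$$t^{-d\cdot\beta}f_{\beta,l}\circ\iota_t\longrightarrow g_{\beta,l}(x)\,z^\beta,\qquad\iota_t^*\omega'\longrightarrow\omega'|_\Sigma,$$
with all derivatives on compact sets. Since the $f_{\beta,l}$ form a basis of sections of a very ample bundle,
$$\omega_t=\omega'+\frac1k\,dd^c\log\sum_{(\beta,l)\in\Gamma}\tau^{-2l}t^{-2d\cdot\beta}|f_{\beta,l}|^2$$
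defines a K\"ahler form on all of $X$, in the class $[\omega]$. Moreover $\iota_t^*\omega_t\to\Omega$.

It follows that $(\iota_t\circ J)^*\omega_t\to\omega_0$ on each $E_i'$. The radial primitive of the difference tends to zero. For small $t$, Moser's argument therefore gives embeddings $E_i\to E_i'$ that pull $(\iota_t\circ J)^*\omega_t$ back to $\omega_0$. Hence $\bigsqcup E_i$ embeds symplectically into $(X\setminus Z,\omega_t)$.

Finally, the segment from $\omega_t$ to $\omega$ consists of cohomologous K\"ahler forms, and $Z$ is symplectic for each of them. Modify the Moser primitive by the differential of a function vanishing on $Z$, so that it annihilates the symplectic normal bundle of $Z$. The Moser field is then tangent to $Z$, and its flow identifies $(X\setminus Z,\omega_t)$ with $(X\setminus Z,\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollaries \ref{balls} and \ref{width}]
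The volume inequality is clearly necessary. Conversely, take general sections $s_0,\ldots,s_m$ of $\mathcal L$ and put $z_j=s_j/s_0$. Hypothesis (1) of Theorem \ref{general} holds by Lemma \ref{genus}, and hypothesis (2) holds with $w=w(\lambda)$ by \eqref{nef}. This proves Theorem \ref{main}. Together with Theorem \ref{upper} it gives Corollary \ref{balls}.

By \eqref{nef} we have $n!\vol\col\geq w(\lambda)^n$. So Corollary \ref{balls} with $N=1$ gives Corollary \ref{width} for non-exceptional orbits. For $\P^n$, and for $Q^n$ with $n\geq3$, the form is a multiple of an integral one, and the width is $w(\lambda)$ by \cite{FLP}. The orbit $\P^1\times\P^{n-1}$ contains a product of two open balls of capacity $w(\lambda)$, hence an open ball of that capacity. Theorem \ref{upper} gives the opposite inequality.
\end{proof}

\begin{example}
Let $K=Sp(2)$ and let $\lambda=(\lambda_1+\lambda_2)\epsilon_1+\lambda_2\epsilon_2$, where $\lambda_1,\lambda_2>0$ are arbitrary real numbers. Then $n=4$, and balls of capacities $a_i$ embed disjointly into $\col$ if and only if
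$$\max a_i<\min\{\lambda_1,\lambda_2\},\qquad\sum a_i^4<4\lambda_1\lambda_2(\lambda_1+\lambda_2)(\lambda_1+2\lambda_2).$$
The theorem of \cite{HP} for this group is the case of one ball and rational $\lambda_1/\lambda_2$.
\end{example}

\begin{proof}[Proof of Theorem \ref{exceptional}]
Rescale so that $w=1$.

(1) One line passes through two general points of $\P^n$, and one conic passes through three general points of $Q^n$. So the inequalities follow from \eqref{gw} and Theorem \ref{upper}. Two equal balls with $1/2<a<(1/2)^{1/n}$ in $\P^n$, or three equal balls with $2/3<a<(2/3)^{1/n}$ in $Q^n$, satisfy the conditions of Corollary \ref{balls} and do not embed.

(2) Repeat the proof of Theorem \ref{main} with $\mathcal L^2$ in place of $\mathcal L$.

(3) Necessity follows from (1), Theorem \ref{upper} and volume. For sufficiency write $Q^n=\{2x_0x_1=x_2^2+\ldots+x_{n+1}^2\}$, and let the circle act with weights $1,-1$ on $x_0,x_1$. The moment map $\Phi=(|x_0|^2-|x_1|^2)/|x|^2$ has critical values $1,0,-1$. Its extrema are the points $[1:0:\ldots:0]$ and $[0:1:0:\ldots:0]$, where all weights have absolute value one. The sets $\{\Phi\geq1-a_1\}$ and $\{\Phi\leq a_2-1\}$ are therefore disjoint symplectic balls of capacities $a_1$ and $a_2$ (see \cite{KT}). This settles the case $N\leq2$, so let $N\geq3$.

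Suppose that $n\geq4$. The K\"ahler cut \cite{BGL} at these two levels is the blow-up $X$ of the two points, with exceptional divisors $Z_1,Z_2$. It carries a K\"ahler form of class $H-a_1Z_1-a_2Z_2$, where $H$ is the hyperplane class. The complement of $Z=Z_1\cup Z_2$ is symplectomorphic to the complement of the two balls. We apply Theorem \ref{general} to $X$ and the remaining balls, with the bound $v=\min\{1/2,\,2-a_1-a_2\}>a_3$ in the role of $w$.

Take $z_1=x_1/x_2$, with $c_1(L_1)=H-Z_1$. For $2\leq j\leq m$ let $z_j$ be a ratio of general quadratic forms in $x_2,\ldots,x_{n+1}$, with $c_1(L_j)=2(H-Z_1-Z_2)$. The map $(z_1,[x_2:\ldots:x_{n+1}])$ is birational onto $\C\times\P^{n-1}$. So the general fiber of $z$ is birational to a smooth intersection of $n-2$ quadrics in $\P^{n-1}$, which has positive genus as $n\geq4$.

The tangent hyperplanes at the two points show that $H-2Z_1$ and $H-2Z_2$ are effective. Hence $dH-m_1Z_1-m_2Z_2$ is pseudo-effective whenever $\max\{m_1,0\}+\max\{m_2,0\}\leq2d$. The classes in hypothesis (2) are
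$$(1-v)H-(a_1-v)Z_1-a_2Z_2$$
and
$$(1-2v)H-(a_1-2v)Z_1-(a_2-2v)Z_2.$$
Both pass this test, because $a_1,a_2<1$, $v\leq1/2$ and $a_1+a_2+v\leq2$.

For $n=3$, cut out only the first ball. Let $z_1,z_2$ be ratios of general quadratic forms in $x_1,\ldots,x_4$, so that $c_1(L_j)=2(H-Z_1)$. Projection from the blown-up point is birational onto $\P^3$, so the general fiber is an elliptic curve. The class $H-a_1Z_1-\frac12c_1(L_j)=(1-a_1)Z_1$ is effective. Thus Theorem \ref{general} applies with the bound $1/2>a_2$.
\end{proof}

\subsection{Further comments}\label{comments}
Theorem \ref{general} does not use homogeneity. It applies, for example, to every smooth $X\subset\P^d$ whose curve sections have positive genus. With the Fubini-Study form in which lines have area one, volume is then the only obstruction to packing $X$ by balls of capacity less than one.

Among the orbits of simple groups with $n\geq3$, Corollary \ref{balls} and \cite{O} leave only the quadrics. It is natural to expect that the three inequalities in Theorem \ref{exceptional}(3) are always sufficient. We have not proved this when at least three capacities are $w/2$ or more, or at least two in the case of $Q^3$. The difficulty is that the linear curve sections of a quadric are conics, which have no handle. For the same reason our result for $\P^1\times\P^{n-1}$, $n\geq3$, is limited to capacities below $w/2$. For the four-dimensional orbits $\P^2$ and $\P^1\times\P^1$, see \cite{MP,B}.

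\end{document}
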